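\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\T}{\mathcal T}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Complex metrics and the generic spectrum of a hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Phillips--Sarnak conjecture for Teichm\"uller spaces of punctured surfaces. Apart from the thrice-punctured sphere and the once-punctured torus, a generic hyperbolic surface of finite area with cusps carries no Maass cusp form. We make no hypothesis on eigenvalue multiplicities. We also prove that a generic closed hyperbolic surface has simple spectrum.

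Both results come from extending the Laplacian to complex metrics of curvature $-1$ in which a short geodesic has complex length. The extension shows that an eigenfunction violating either statement has vanishing periods over all simple closed geodesics, and we prove that this is impossible.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $S$ be an oriented surface of genus $g$ with $n$ punctures, where $2g-2+n>0$, and write $\T(S)$ for its Teichm\"uller space of complete hyperbolic metrics of finite area. Each $X\in\T(S)$ has a Laplacian $\Delta\geq0$. A \textbf{cusp form} is an $L^2$ eigenfunction with positive eigenvalue whose mean over every closed horocycle is zero. We denote by $E(X,\lambda)$ the space of cusp forms with eigenvalue $\lambda$. If $n=0$, this is the whole eigenspace. If $n\geq1$, the essential spectrum is $[\frac14,\infty)$, and every $L^2$ eigenfunction with eigenvalue in this interval is a cusp form.

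We call a subset of $\T(S)$ \textbf{thin} if it lies in a countable union of real analytic submanifolds of positive codimension. Thin sets are meagre and have measure zero. A property is \textbf{generic} if it holds outside a thin set. We state our results on generic surfaces (Theorems A and B) first, and then the two results on periods from which they follow (Theorems C and D).

\subsection{Cusp forms on a generic surface}
Selberg proved that congruence surfaces have enough cusp forms to satisfy Weyl's law. Phillips and Sarnak \cite{PS} found a criterion for a cusp form to be destroyed by a deformation in $\T(S)$. This led to the conjecture that a generic surface with cusps has only finitely many eigenvalues, the once-punctured torus being an exception (see \cite{Sa}). On that surface, all eigenfunctions that are odd under the elliptic involution are cusp forms.

\begin{thma}
Let $n\geq1$. If $(g,n)\neq(0,3),(1,1)$, then a generic $X\in\T(S)$ has no non-zero cusp form. In particular, it has no eigenvalue in $[\frac14,\infty)$ and only finitely many eigenvalues in all. If $(g,n)=(1,1)$, then every cusp form on a generic $X$ is odd.
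\end{thma}

Colin de Verdi\`ere \cite{CdV} removed embedded eigenvalues by perturbations that do not preserve the curvature. In constant curvature, Wolpert \cite{W2}, Judge \cite{J1} and Luo \cite{Luo} proved that cusp forms disappear, or that Weyl's law fails, in various families. Their conclusions assume unproved bounds for the multiplicities of eigenvalues of congruence groups. The closest unconditional result that we know is due to Hillairet and Judge \cite{HJ}: a generic hyperbolic triangle with one cusp has no embedded Neumann eigenvalue. We are not aware of an earlier unconditional proof of the conjecture for any $\T(S)$.

\begin{remark}
Theorem A does not decide the question for any given surface, and we do not treat orbifolds.
\end{remark}

\subsection{Simplicity of the spectrum}
Uhlenbeck \cite{Uh} proved that a generic Riemannian metric on a closed manifold has simple spectrum. Her argument needs an infinite dimensional space of perturbations. Finite dimensional families require other methods, as in the work of Hillairet and Judge on Euclidean triangles \cite{HJ2}. As far as we know, the case of hyperbolic surfaces has remained open.

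\begin{thmb}
Let $n=0$ and $g\geq2$. Every eigenvalue of a generic $X\in\T(S)$ is simple. Moreover, for each $\lambda>0$, the surfaces having $\lambda$ as an eigenvalue form a thin set.
\end{thmb}

\subsection{Complex metrics and periods}
The \textbf{period} of a function $u$ over a simple closed geodesic $\gamma$, with unit normal $\nu$, is
\[
P_\gamma(u)=\Big(\int_\gamma u,\ \int_\gamma\partial_\nu u\Big)\in\C^2 .
\]
A \textbf{branch} along a real analytic path $X_r$ in $\T(S)$ is a positive real analytic function $\lambda(r)$ such that $E(X_r,\lambda(r))\neq0$ for all $r$. A \textbf{pinching path} for $\gamma$ is a path $X_\ell$ along which the length $\ell$ of $\gamma$ decreases to $0$ and the other Fenchel--Nielsen coordinates stay fixed, twists being measured in full turns. Its limit $Y$ is a possibly disconnected surface with two new cusps.

The next statement uses a condition on the scattering matrix of $Y$, which we call being \emph{unbalanced} (Definition \ref{def:unb}). It always holds if $\gamma$ separates, and it is generic if $(g,n)\neq(1,1)$.

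\begin{thmc}
Let $\lambda(\ell)$ be a branch along a pinching path for $\gamma$, and put $E_\ell=E(X_\ell,\lambda(\ell))$. Assume one of the following:
\begin{enumerate}
\item[(i)] $n\geq1$ and $Y$ is unbalanced;
\item[(ii)] $n=0$ and $\dim E_\ell\geq2$ for all $\ell$;
\item[(iii)] $\lambda$ is constant.
\end{enumerate}
Then either $P_\gamma$ vanishes on $E_\ell$ for all $\ell$ outside a discrete set, or $\lambda$ is a constant in $\Q\cap(0,\frac14]$.
\end{thmc}

The vanishing in Theorem C is exact. It therefore propagates through $\T(S)$ by analytic continuation, and we can impose it for all $\gamma$ at once.

The idea behind Theorem C comes from El Emam and Sagman \cite{ES}. They replace a hyperbolic metric by a complex metric of curvature $-1$, obtained by pulling back $-4\,dz_1dz_2/(z_1-z_2)^2$ under two developing maps that need not be complex conjugate (see also \cite{BEE,Kim}). The resulting elliptic operators depend holomorphically on the parameters. They study these operators by analytic Fredholm theory and on a locus where the equations decouple, and they use the complex family to prove an identity on the real locus. We use this method, though none of their theorems, at the boundary of $\T(S)$.

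The eigenvalue problem on $X_\ell$, with $\lambda=s(1-s)$, depends on $\ell$ through three quantities: $\ell$ itself, the plumbing parameter $t=e^{-2\pi^2/\ell}$, and $\xi=\ell^{2s-1}$. We make them independent complex variables. The problem extends holomorphically to sectors of opening greater than $\pi$ in $\ell$, and the two sides of $\gamma$ decouple at $t=0$, except for their means over the circles parallel to $\gamma$. Under (i) or (ii) the problem is overdetermined, so $\xi$ can be eliminated, and $s$ is algebraic over a ring of germs that do not oscillate. A non-zero period would make $\ell^{2s-1}$ algebraic over this ring as well, which forces $s$ to be a rational constant.

It remains to show that the periods cannot all vanish. By induction, only punctured spheres need attention. Recall that a four-punctured sphere has a Klein four-group of orientation preserving isometries. They permute the cusps by double transpositions and preserve each simple closed geodesic.

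\begin{thmd}
Let $g=0$ and $n\geq4$. Let $X_\ell$ be a pinching path for a curve $\alpha$ that encloses two punctures, with limit $Y_1\sqcup Y_2$, where $Y_1$ contains these two punctures. For a sequence $\ell\to0$, let $u_\ell$ be real cusp forms on $X_\ell$ with unit norm and bounded eigenvalues, all of whose periods vanish.
\begin{enumerate}
\item If $n\geq5$, then no subsequence of $u_\ell$ converges to zero on $Y_2$.
\item If $n=4$ and $\iota$ is an element of the Klein group that exchanges the sides of $\alpha$, then the $u_\ell$ are not all $\iota$-invariant.
\end{enumerate}
\end{thmd}

\subsection{Outline of paper and proofs}
Section \ref{sec:prelim} contains the preliminaries. If Theorem A or B fails, there is a family of eigenfunctions over an open subset of $\T(S)$, and it can be followed along every pinching path with bounded eigenvalue. The strategy of following a branch into a degeneration, where it meets the spectrum of the mean values, is that of Wolpert \cite{W1,W2}, Judge \cite{J1,J2} and Hillairet--Judge \cite{HJ}.

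In Section \ref{sec:complex} we construct the complex family and reduce it to a finite matrix. The use of wide sectors to exclude oscillation is classical in the study of limit cycles \cite{Il}. We prove Theorem C in Section \ref{sec:C}.

In Section \ref{sec:D} we prove Theorem D. We apply Dehn twists about $\alpha$ to a curve crossing it and take divided differences of the periods. In the limit, these give all moments of the Cauchy data of a cusp form along an infinite geodesic. We deduce Theorems A and B in Section \ref{sec:AB}.

\section{Preliminaries}\label{sec:prelim}
The letters $c$ and $C$ in estimates denote positive constants independent of $\ell$. We use both the upper half-plane and the hyperboloid $\HH\subset\R^{2,1}$. In the latter, an oriented geodesic is given by its unit normal $\nu\in\R^{2,1}$, and the signed distance $\rho$ to it satisfies $\sinh\rho=\langle\cdot,\nu\rangle$.

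\subsection{Collars and analytic families}
For $\ell\geq0$, put
\[
V_\ell(y)=\frac{\ell^2}{\sin^2(\ell y)},\qquad z_\ell(\theta+iy)=\frac2\ell\tanh\frac{\ell(\theta+iy)}2,
\]
so that $V_0=y^{-2}$ and $z_0$ is the identity. The metric
\begin{equation}\label{eq:collar}
V_\ell(y)(dy^2+d\theta^2),\qquad 0<y<\pi/\ell,\quad\theta\in\R/\Z,
\end{equation}
is a hyperbolic cylinder whose core has length $\ell$, or a cusp if $\ell=0$. Its developing map is $z_\ell$. With $x=\ell\cot(\ell y)=\ell\sinh\rho$ and $w=x^2+\ell^2$, the metric becomes $dx^2/w+w\,d\theta^2$.

The Fourier coefficients of a function with respect to $\theta$ are its \textbf{modes}. The $k$-th mode of an eigenfunction solves
\begin{equation}\label{eq:mode}
f''(y)=(\omega^2-\lambda V_\ell(y))f(y),\qquad\omega=2\pi|k|.
\end{equation}
In particular, $P_\gamma(u)=0$ if and only if the zero mode of $u$ vanishes throughout the collar of $\gamma$.

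Below, a family of metrics or maps is called analytic if it is analytic in the parameter with values in $C^k$ on compact sets, for every $k$.

\begin{lem}\label{lem:family}
\begin{enumerate}
\item Near any point, $\T(S)$ is represented by an analytic family of metrics on $S$, with analytic developing maps, that is constant on the regions $y\geq1$ of the cusps.
\item Let $X_\ell$ be a pinching path, put $X_0=Y$, and let $h\geq2$. Remove from $X_\ell$ the regions $y>h$ of the cusps and the region $h<y<\pi/\ell-h$ of the collar. For small $\ell\geq0$, the remainder is represented by a metric $g_\ell$ on a fixed compact surface $K$, with fixed coordinates $(y,\theta)$ near $\partial K$. The metrics and their holonomies are analytic in $\ell^2$ at $0$, and any chosen end may be developed by $z_\ell$. The same holds if we cut the collar at $|x|=1/h$ and use the coordinates $(x,\theta)$ there.
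\end{enumerate}
\end{lem}
\begin{proof}
The seams of a pair of pants with boundary lengths $\ell_1,\ell_2,\ell_3\geq0$ develop to three geodesics whose unit normals satisfy $\langle\nu_i,\nu_j\rangle=-\cosh(\ell_k/2)$. Their Gram matrix is invertible and analytic in the $\ell_k^2$. We may take $\nu_1,\nu_2$ to be the normals of the lines $\theta=0,\frac12$ developed by $z_{\ell_3}$, and then $\nu_3$ is analytic by the implicit function theorem. Doing this at each end gives three analytic bases with the same Gram matrix, so the isometries between them are analytic. After gluing, the holonomy and the positions of the ends are therefore analytic in the parameters of (1), and in $\ell^2$ in (2).

Cover $K$ by a neighbourhood of $\partial K$ and finitely many discs in its interior. Over the former, the maps $z_\ell$ and $z_0$ give an equivariant map to $\HH$. Over each disc, take the developing map at $\ell=0$ on one lift and extend it equivariantly. Average these maps in $\R^{2,1}$ with a fixed partition of unity, and project radially to $\HH$. The result is equivariant and analytic in $\ell^2$. It is the developing map when $\ell=0$, so it is an immersion for small $\ell$. Let $g_\ell$ be the pulled back metric. Reattaching the collar and the cusps gives a complete surface with the holonomy of $X_\ell$, which is therefore $X_\ell$. The other assertions are proved in the same way.
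\end{proof}

\subsection{Periods}
Let $q$ solve
\begin{equation}\label{eq:legendre}
((1+v^2)q'(v))'+\lambda q(v)=0.
\end{equation}
Then $q_\nu=q(\langle\cdot,\nu\rangle)$ is a $\lambda$-eigenfunction on $\HH$. If $u$ is another one, Green's form $[u,q_\nu]=u*dq_\nu-q_\nu*du$ is closed; compare the period functions of Lewis and Zagier \cite{LZ}. If $u$ is invariant under a hyperbolic element $\gamma$ whose axis has normal $\nu$, then, with a suitable orientation and for every $z$,
\begin{equation}\label{eq:green}
\int_z^{\gamma z}[u,q_\nu]=q'(0)\int_\gamma u-q(0)\int_\gamma\partial_\nu u .
\end{equation}

\subsection{Sheets and branches}
A \textbf{sheet} is a connected open set $U\subset\T(S)$ with an analytic function $\lambda:U\to(0,\infty)$ such that the spaces $E(X,\lambda(X))$ form a vector bundle of positive rank. The following is standard perturbation theory.

\begin{prop}\label{prop:sheets}
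\begin{enumerate}
\item Let $m\geq1$. If the set of $X$ with $\dim E(X,\lambda)\geq m$ for some $\lambda>0$ is not thin, there is a sheet of rank at least $m$. If the set of $X$ with $E(X,\lambda_0)\neq0$ is not thin, there is a sheet with $\lambda\equiv\lambda_0$.
\item A sheet continues to a branch along every analytic path that starts in $U$.
\item Along a branch, there is a continuous vector bundle of cusp forms whose fibres equal $E(X_r,\lambda(r))$ outside a discrete set. For each $\gamma$, the rank of $P_\gamma$ on the fibres is constant outside a discrete set.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Delta'$ be the operator defined by the Dirichlet form on the $H^1$ functions whose zero modes vanish for $y\geq2$ in every cusp. It has compact resolvent \cite{CdV}. The space $E(X,\lambda)$ is cut out of $\ker(\Delta'-\lambda)$ by finitely many linear forms, the Cauchy data of the zero modes at $y=\frac32$. In the families of Lemma \ref{lem:family}(1), the Dirichlet form and the $L^2$ product are analytic on a fixed domain, so the theory of \cite[Chapter VII]{Kato} applies. On an analytic family of eigenfunctions the above linear forms are analytic. So are the periods, by \eqref{eq:green} applied to a fixed path.

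Locally in $X$, a bounded part of the spectrum of $\Delta'$ is the spectrum of an analytic family of symmetric matrices. Outside a proper analytic subset, its eigenvalues and eigenspaces are locally analytic. Outside a further such subset, the linear forms have constant rank on each eigenspace. Countably many of these pieces account for all $X$ and $\lambda$, which gives (1).

Along a path, Rellich's theorem shows that the eigenvalues and eigenprojections of $\Delta'$ are analytic, also through crossings. Since $|\lambda'|\leq C\lambda$ locally, they continue along the whole path. A branch is one of these countably many curves, and it meets the others in a discrete set. Finally, an analytic matrix in one variable has constant rank outside a discrete set, and its kernel extends across that set as a vector bundle. The generic ranks do not depend on the local family, and (2) and (3) follow.
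\end{proof}

\begin{lem}\label{lem:small}
No sheet has a constant eigenvalue in $(0,\frac14]$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:sheets}(2), such a constant $\lambda$ would be an eigenvalue of every $X$. If all curves of a pants decomposition are short enough, test functions supported in the separate pairs of pants give $2g-2+n$ eigenvalues below $\lambda$. But there are at most $2g-2+n$ eigenvalues in $[0,\frac14]$, counted with multiplicity \cite{OR,BMM}.
\end{proof}

\subsection{Limits along a pinching path}
Results like the next two lemmas are due to Wolpert \cite{W1} and Judge \cite{J2}. We include proofs for our families.

\begin{lem}\label{lem:limit}
A branch along a pinching path has a finite limit as $\ell\to0$.
\end{lem}
\begin{proof}
Put $\tau=-\log\ell$ and $\mu=\ell^2(\lambda+1)$. Use Lemma \ref{lem:family}(2) with the coordinate $x$, and let $u$ be an analytic family of real unit eigenfunctions, with modes $f_k(x)$. For each $\ell$, choose $a\in[\frac14,\frac12]$ such that the integral of $u^2+|du|^2$ over the circles $x=\pm a$ is at most $C(\lambda+1)$. The area form of the collar is $dx\,d\theta$, and the $\tau$-derivative of the metric is $O(\ell^2)$ outside $|x|\leq a$. Hence
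\[
\frac{d\lambda}{d\tau}=2\sum_kJ_k+O(\ell^2\lambda),\qquad J_k=\ell^2\int_{-a}^a\Big(\frac{\omega^2|f_k|^2}{w^2}-|f_k'|^2\Big)dx .
\]
Clearly $J_0\leq0$. We bound the other terms in two ways.

First, put $v=x/\ell$ and $\kappa=\omega/\ell$. The Poincar\'e inequality on $|v|\leq2\kappa^{-1/2}$ gives
\[
\int\big(|\partial_vf|^2+\tfrac12\kappa^2\min(v^2,1)|f|^2\big)\geq c\kappa\int|f|^2 .
\]
Since $1-(1+v^2)^{-2}\geq\frac12\min(v^2,1)$, we get $\ell^2J_k\leq(\omega^2-c\ell\omega)\|f_k\|^2$.

Second, multiply $-(wf_k')'+\omega^2f_k/w=\lambda f_k$ by $\overline{f_k}/w$ and integrate by parts. As $(x/w)'\geq-1/w$,
\[
\omega^2\int\frac{|f_k|^2}{w^2}\leq(\lambda+1)\int\frac{|f_k|^2}{w}+B_k,
\]
where the boundary terms satisfy $\sum|B_k|\leq C(\lambda+1)$. Using $2(\lambda+1)/w\leq\omega^2/w^2+(\lambda+1)^2/\omega^2$, we get $\ell^2J_k\leq\mu^2\omega^{-2}\|f_k\|^2+2\ell^4|B_k|$. Altogether,
\begin{equation}\label{eq:mu}
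\frac{d\mu}{d\tau}\leq-2\mu+2\max_{\omega\in2\pi\Z_{>0}}\min\{\omega^2-c\ell\omega,\ \mu^2\omega^{-2}\}+C\ell^2\mu .
\end{equation}

The maximum is at most $\mu$, so $d\mu/d\tau\leq C\ell^2\mu$ and $\mu$ has a finite limit $\mu_0$. If $\mu_0>0$ is not one of the numbers $\omega^2$, then eventually $d\mu/d\tau\leq-c$, which is absurd. If $\mu_0=\omega^2>0$, then eventually $d\mu/d\tau\leq-2(\mu-\mu_0)-c\ell$, so $\mu-\mu_0\leq-c\ell+C\ell^2$. This contradicts the bound $\mu-\mu_0\geq-C\ell^2$ obtained by integrating $d\mu/d\tau\leq C\ell^2$. Thus $\mu_0=0$.

Now \eqref{eq:mu} gives $d\log\mu/d\tau\leq-2+\mu+C\ell^2$, so $\mu=O(\ell)$ and $d\log(\lambda+1)/d\tau\leq C\ell$. Since $\ell$ is integrable in $\tau$ and $\lambda>0$, the limit exists and is finite.
\end{proof}

\begin{lem}\label{lem:decay}
Let $X_\ell$ be a pinching path for $\gamma$. For a sequence $\ell\to0$, let $u_\ell$ be real unit cusp forms with bounded eigenvalues and $P_\gamma(u_\ell)=0$. Then, in the collar,
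\begin{equation}\label{eq:decay}
|u_\ell|+|du_\ell|\leq C\exp\big(-1/(\ell\cosh\rho)\big),
\end{equation}
and a subsequence converges smoothly on compact sets to a non-zero cusp form on $Y$.
\end{lem}
\begin{proof}
Choose $h$ so that $\lambda V_\ell\leq2\pi^2$ on $h\leq y\leq\pi/\ell-h$. As the zero mode vanishes, $I(y)=\int u_\ell^2\,d\theta$ satisfies $I''\geq4\pi^2I$ there. It is bounded at both ends by elliptic estimates. Thus $I\leq Ce^{-2\pi d}$, where $d=\min(y,\pi/\ell-y)\geq1/(\ell\cosh\rho)$. Interior estimates in the flat metric give \eqref{eq:decay}. The same argument applies in the cusps. So no $L^2$ mass escapes, and a subsequence converges to a unit eigenfunction whose zero modes vanish in all cusps of $Y$. It is not locally constant, so its eigenvalue is positive.
\end{proof}

\subsection{Eisenstein series}\label{sec:eis}
We recall some facts from \cite{Iw}. Each cusp $i$ of $Y$ has an Eisenstein series $\mathcal E_i(s)$, with eigenvalue $s(1-s)$ and zero mode $\delta_{ij}y^s+\phi_{ij}(s)y^{1-s}$ in the cusp $j$. It is meromorphic in $s$, and its poles in $\operatorname{Re}s>\frac12$ are real. The matrix $(\phi_{ij})$ is symmetric, and for $\operatorname{Re}s>1$,
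\begin{equation}\label{eq:dirichlet}
\phi_{ij}(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\sum_\eta e^{-s\,d(\eta)} .
\end{equation}
Here $\eta$ runs over the geodesics from $i$ to $j$, and $d(\eta)\geq0$ is the length of $\eta$ between the horocycles $y=1$ at its two ends. Only finitely many $\eta$ have $d(\eta)$ below a given bound. Thus $\phi_{ij}\equiv0$ exactly when $i$ and $j$ lie in different components.

Let $Y$ be the limit of a pinching path. We label its new cusps $+,-$ and its old cusps $1,\dots,n$.

\begin{defn}\label{def:unb}
For $n\geq1$, we call $Y$ \textbf{unbalanced} if $D=\phi_{1-}^2\phi_{++}-\phi_{1+}^2\phi_{--}$ is not identically zero.
\end{defn}

\begin{lem}\label{lem:unb}
If $\gamma$ separates, every $Y$ is unbalanced. If $\gamma$ does not separate and $(g,n)\neq(1,1)$, a generic $Y$ is unbalanced.
\end{lem}
\begin{proof}
In the first case, exactly one of the two terms of $D$ vanishes identically. In the second case, for fixed $s>1$, the series $\mathcal E_i(s)$ is obtained from a cut-off of $y^s$ by means of the resolvent at $s(1-s)<0$. So $D(s)$ is analytic in $Y$ by Lemma \ref{lem:family}(1), and it suffices to find one unbalanced $Y$.

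Let $d_{ij}$ be the least $d(\eta)$ in \eqref{eq:dirichlet}. If $D\equiv0$, then $2d_{1-}+d_{++}=2d_{1+}+d_{--}$. The largest embedded horoball at the cusp $-$ has area $e^{d_{--}/2}$, so $d_{--}$ is bounded on Teichm\"uller space. Since $Y$ is not a thrice-punctured sphere, we can pinch a curve that encloses the cusps $1$ and $+$. Then $d_{1+}$ stays bounded while $d_{1-}\to\infty$, and the equality fails.
\end{proof}

\section{The Laplacian at complex length}\label{sec:complex}
For complex $\ell$, the metric \eqref{eq:collar} is the pullback of $-4\,dz_1dz_2/(z_1-z_2)^2$ by the pair $z_\ell(\theta\pm iy)$. Likewise, the metrics $g_\ell$ of Lemma \ref{lem:family}(2) extend to a holomorphic family of complex metrics on $K$, for $\ell$ in a disc. The long collar has no such extension across $\ell=0$. We show that its effect on the eigenvalue problem extends to two large sectors.

\subsection{Tame functions}
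For small $\delta,\ell_0>0$, let
\[
\Sigma_+=\{0<|\ell|<\ell_0,\ -\delta<\arg\ell<\pi+\delta\},\qquad\Sigma_-=-\Sigma_+ .
\]

\begin{defn}
Let $O$ be a neighbourhood of a point $v_0\in\C^d$. A \textbf{tame function} with values in a Banach space is a pair $F=(F_+,F_-)$ of bounded holomorphic functions on $\Sigma_\pm\times O$ such that $\|F_+-F_-\|\leq Ce^{-c/|\ell|}$ where both are defined. We allow $\delta$, $\ell_0$ and $O$ to shrink. For $\ell>0$, the value of $F$ means that of $F_+$.
\end{defn}

We use the following classical theorem (see \cite{Bal}). The parameter is included by taking values in a space of bounded holomorphic functions on $O$.

\begin{thm}[Ramis--Sibuya, Watson]\label{thm:RS}
After shrinking, $F_+$ and $F_-$ have a common asymptotic expansion $\sum_jF_j(v)\ell^j$, with $N$-th remainder at most $C^{N+1}N!\,|\ell|^N$. Since the openings exceed $\pi$, the vanishing of all $F_j$ implies $F_\pm\equiv0$.
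\end{thm}

In particular, $F$ has a uniform limit $F(0,v)$. It follows that $\Psi\circ F$ is tame whenever $\Psi$ is holomorphic near $F(0,v_0)$. By Cauchy's estimates, $\ell\,\partial_\ell$ and $\partial_v$ preserve tameness. So does contour integration in $v$.

Put $t(\ell)=e^{-2\pi^2/\ell}$. Let $\mathcal R$ be the ring of germs, as $\ell\to0^+$, of the functions $F(\ell,t(\ell))$, where $F(\ell,t)$ is scalar and tame near $t=0$. It lies in the field of germs of complex valued meromorphic functions on real intervals $(0,\epsilon)$. Let $\K$ be the subfield of germs that are algebraic over $\mathcal R$.

\begin{lem}\label{lem:field}
A non-zero element of $\K$ has no zeros or poles for small $\ell$. If $s\in\K$ and $\ell^{2s-1}\in\K$, then $s$ is a rational constant.
\end{lem}
\begin{proof}
Expand $F$ in powers of $t$ and apply Theorem \ref{thm:RS} to the first non-zero coefficient. This shows that every non-zero $A\in\mathcal R$ satisfies
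\begin{equation}\label{eq:leading}
A\sim a\,\ell^jt(\ell)^k\qquad\text{for some }a\in\C^*\text{ and }j,k\in\Z_{\geq0}.
\end{equation}
A non-zero element of $\K$ is a root of a polynomial over $\mathcal R$ with non-zero leading and constant coefficients. The first assertion follows.

The ring $\mathcal R$ contains $\ell$ and is preserved by $\ell^2\,d/d\ell$, so $\K$ is closed under differentiation. By \eqref{eq:leading}, the non-zero terms of a sum $\sum A_i(\log\ell)^i$ have distinct orders of growth, so $\log\ell\notin\K$. The logarithmic derivative of $\ell^{2s-1}$ is $(2s-1)/\ell+2s'\log\ell$, and hence $s'=0$.

Suppose $s\notin\Q$ and $\sum A_i\ell^{i(2s-1)}=0$ non-trivially. The exponents of $\ell$ in the leading terms of the summands are distinct. Dividing by the largest order of growth, we find a non-zero trigonometric polynomial in $\log\ell$ that tends to zero, which is impossible.
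\end{proof}

Given a branch along a pinching path, we write $\lambda(\ell)=s(\ell)(1-s(\ell))$ with $s(\ell)\in[\frac12,1)\cup(\frac12+i\R_{\geq0})$. By Lemma \ref{lem:limit}, $s(\ell)$ has a limit $s_0$. From now on, tame functions of $(\ell,t,s)$ are defined near $(t,s)=(0,s_0)$, and \emph{along the branch} means at the points $(\ell,t(\ell),s(\ell))$ for small $\ell>0$.

\begin{lem}\label{lem:weier}
Suppose that a scalar tame function $F$ vanishes along the branch and that $F(0,0,\cdot)\not\equiv0$. Then the restriction of every scalar tame function to the branch lies in $\K$. In particular, $s\in\K$.
\end{lem}
\begin{proof}
Let $\Pi(s)$ be the Weierstrass polynomial of $F$ in $s$. The power sums of its roots are the integrals of $\zeta^jF_s/F$ over a small circle about $s_0$, so its coefficients are tame in $(\ell,t)$. The product $\Pi(s)\Pi(1-s)$ is a non-zero polynomial in $s(1-s)$. As $\lambda$ is analytic, $\lambda\in\K$. Thus $\lambda-\frac14$ is identically zero or has no zeros for small $\ell$. Hence $s$ is analytic for small $\ell$ and lies in $\K$. For a tame $G$ and a root $s$ of $\Pi$,
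\[
G(s)=\frac1{2\pi i}\oint\frac{G(\zeta)}{\Pi(\zeta)}\,\frac{\Pi(\zeta)-\Pi(s)}{\zeta-s}\,d\zeta ,
\]
and the right side is a polynomial in $s$ with tame coefficients.
\end{proof}

\subsection{The non-zero modes in the collar}
For $k\neq0$, let $N_k^0$ and $N_k^1$ be the values of $-f'(h)/f(h)$ for the solutions of \eqref{eq:mode} that are even and odd about $y=\pi/2\ell$.

\begin{prop}\label{prop:DN}
For $h$ large, there are functions $N_k^j(\ell,t,s)$ that agree with these numbers when $\ell>0$ and $t=t(\ell)$, and such that the functions $N_k^j/\omega$ are tame, with domains and constants independent of $k$. At $\ell=t=0$, both equal $-f'(h)/f(h)=\omega+O(1)$, where $f$ is the decaying solution in a cusp.
\end{prop}
\begin{proof}
Take $\delta=\pi/8$ and $\ell_0<1/2h$. For $\ell\in\Sigma_+$, choose $y_1\in[h,1/(2|\ell|)]$ and $\varphi\in[-\frac\pi4,\frac\pi4]$ with $\frac\pi8<\arg\ell+\varphi<\frac{7\pi}8$. Consider the path in the complex $y$-plane that follows the upper semicircle from $-h$ to $h$, then the segment $[h,y_1]$, and then the ray $y_1+e^{i\varphi}\R_{\geq0}$.

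Along this path $\operatorname{Re}y$ increases. Also, $\ell y$ stays within distance $\frac12$ of the sector $\frac\pi8\leq\arg z\leq\frac{7\pi}8$, and $z/\sin z$ is bounded on that set. So $|V_\ell|\leq C|y|^{-2}$ and $\int|V_\ell|\,|dy|\leq C/h$, with $C$ absolute. For $h$ large, we can therefore solve
\begin{equation}\label{eq:volterra}
m(y)=1-\lambda\int_y^\infty\frac{1-e^{-2\omega(y'-y)}}{2\omega}\,V_\ell(y')\,m(y')\,dy'
\end{equation}
along the path by iteration, with $|m-1|\leq\frac14$ and $|m'|\leq\frac14$ for all $\omega\geq2\pi$. The function $e^{-\omega y}m(y)$ solves \eqref{eq:mode}. By Cauchy's theorem, applied to the terms of the iteration, it does not depend on $y_1$ or $\varphi$. Hence it is holomorphic in $(\ell,s)$. Call this solution $m_+$. Since $V_\ell$ is even in $\ell$, replacing $\ell$ by $-\ell$ gives a solution $m_-$ for $\ell\in\Sigma_-$.

If $\ell\in\Sigma_+\cap\Sigma_-$, choose $y_1=1/(2|\ell|)$ for both solutions. The expression $m_+m_-'-m_-m_+'$ is a constant multiple of $e^{2\omega y}$ and is bounded at $y_1$. It is therefore $O(e^{-c/|\ell|})$ on the semicircle, uniformly in $\omega$, and so is $(m_-/m_+)'$. It follows that
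\[
r_1=\frac{m'(h)}{m(h)},\qquad r_2=\frac{m(-h)}{m(h)},\qquad r_3=\frac{m'(-h)}{m(h)}
\]
are tame, uniformly in $k$.

Now let $\ell>0$. Integrating along rays of direction $\pi/4$ extends $m_+$ to the closed upper half-plane minus $(\pi/\ell)\Z$. The extension has period $\pi/\ell$, because $V_\ell$ does. So the Cauchy data of $m_+$ at $\pi/\ell-h$ are its Cauchy data at $-h$. With $f=e^{-\omega y}m_+$, the even and odd solutions are $f(y)\pm f(\pi/\ell-y)$. Writing $T_k=(e^{4\pi h}t)^{|k|}$, we obtain
\[
N_k^j=\frac{\omega-r_1-(-1)^jT_k(\omega r_2-r_3)}{1+(-1)^jT_kr_2}
\]
at $t=t(\ell)$. We take this as the definition for all small $t\in\C$. It has the required tameness. As $\ell\to0$, dominated convergence in \eqref{eq:volterra} gives the solution with potential $y^{-2}$. For that solution the ray can be rotated to the real axis, which proves the last assertion.
\end{proof}

\subsection{Reduction to a matrix}
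Fix $h$ as above and let $(K,g_\ell)$ be as in Lemma \ref{lem:family}(2). Its boundary circles are labelled by $i\in\{+,-,1,\dots,n\}$. On each of them we use the coordinate $y$ that increases out of $K$; on the circle $-$ this means replacing $y$ by $\pi/\ell-y$. We write $u_i$ for the mean of $u$ over the circle $i$.

Define $N:H^{1/2}(\partial K)\to H^{-1/2}(\partial K)$ as follows. It kills the zero modes. On the two circles of the collar, it multiplies the even and odd parts of the $k$-th mode by $N_k^0$ and $N_k^1$. On the other circles, it multiplies the $k$-th mode by $N_k^0(0,0,s)$. By Proposition \ref{prop:DN}, $N$ is tame in the operator norm. So is the bilinear form
\[
B(u,v)=\int_K\big(g_\ell^{-1}(du,dv)-s(1-s)uv\big)\,dA_{g_\ell}+\int_{\partial K}(Nu)\,v\,d\theta
\]
on $H^1(K)$. Let $\mathcal S(\ell,t,s)$ be the space of $u\in H^1(K)$ for which there are numbers $u_i'$ with
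\begin{equation}\label{eq:weak}
B(u,v)=\sum_iu_i'v_i\qquad\text{for all }v\in H^1(K).
\end{equation}
This says that $u$ is an eigenfunction of the Laplacian of $g_\ell$, and that $\partial_yu=-Nu+u_i'$ on the circle $i$. Thus $(u_i,u_i')$ are the Cauchy data of the zero modes, and no condition is imposed on them. Let $\mathcal S^c\subset\mathcal S$ be the subspace on which $u_i=u_i'=0$ for $i=1,\dots,n$.

\begin{prop}\label{prop:matrix}
\begin{enumerate}
\item The space $\mathcal S^c(\ell,t,s)$ is identified with the kernel of a finite matrix with tame entries, in such a way that $u_\pm$ and $u_\pm'$ are linear forms with tame coefficients.
\item Along the branch, $\mathcal S^c$ contains $E_\ell$ and is invariant under complex conjugation, and $\sum_\pm(u_\pm'v_\pm-u_\pm v_\pm')=0$ for all $u,v\in\mathcal S^c$.
\item If $\operatorname{Re}s>\frac12$ and $s\notin\R$, then $\mathcal S^c(0,0,s)$ lies in the span of $\mathcal E_+(s)$ and $\mathcal E_-(s)$.
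\end{enumerate}
\end{prop}
\begin{proof}
At $(0,0,s_0)$, the form $B$ is coercive up to a compact term. So \eqref{eq:weak} describes the kernel of a tame family of operators $H^1(K)\oplus\C^{n+2}\to H^1(K)^*$ that is Fredholm at this point. Split the source and the target using the kernel and the range at this point. The block from the complement of the kernel to the range has a tame inverse. Eliminating it leaves a finite tame matrix, to which we append the rows $u_i,u_i'$ for $1\leq i\leq n$. This proves (1).

Along the branch, $N$ is the actual Dirichlet-to-Neumann operator of the collar and the cusps on non-zero modes. It is real and symmetric, and hence so is $B$. Restriction to $K$ is injective on $E_\ell$ by unique continuation. This gives (2).

An element of $\mathcal S^c(0,0,s)$ extends to an eigenfunction on $Y$ whose non-zero modes decay exponentially. Subtract the combination of $\mathcal E_\pm(s)$ that has the same coefficients of $y^s$. The difference is an $L^2$ eigenfunction with non-real eigenvalue, so it is zero.
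\end{proof}

\section{Vanishing of periods}\label{sec:C}
We keep the notation of Section \ref{sec:complex} and assume the hypotheses of Theorem C.

\subsection{The zero mode in the collar}
For $k=0$, equation \eqref{eq:mode} is \eqref{eq:legendre} in the variable $v=x/\ell$. It has the solution
\[
e_s=x^{-s}\,{}_2F_1\big(\tfrac s2,\tfrac{s+1}2;s+\tfrac12;-\ell^2/x^2\big),
\]
which is $y^s$ when $\ell=0$. The Cauchy data of $e_s$ and $e_{1-s}$ at $y=h$ are holomorphic in $(\ell,s)$ near $(0,s_0)$, and $e_s'e_{1-s}-e_se_{1-s}'=2s-1$. Evaluating at $y=h$, we define tame linear forms on $\mathcal S^c$ by
\[
a_\pm=u_\pm'e_{1-s}-u_\pm e_{1-s}',\qquad b_\pm=u_\pm e_s'-u_\pm'e_s .
\]
For $s\neq\frac12$, the zero mode at the circle $\pm$ is $(a_\pm e_s+b_\pm e_{1-s})/(2s-1)$. Put $a_j=a_++(-1)^ja_-$ and $b_j=b_++(-1)^jb_-$ for $j=0,1$.

The even and odd solutions of \eqref{eq:legendre} are ${}_2F_1(\frac s2,\frac{1-s}2;\frac12;-v^2)$ and $v\,{}_2F_1(\frac{1+s}2,1-\frac s2;\frac32;-v^2)$. By Gauss's connection formula, for $v>0$ they equal $A_j(s)\ell^se_s+A_j(1-s)\ell^{1-s}e_{1-s}$, where
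\[
A_0(s)=\frac{\sqrt\pi\,\Gamma(\frac12-s)}{\Gamma(\frac{1-s}2)^2},\qquad A_1(s)=\frac{\sqrt\pi\,\Gamma(\frac12-s)}{2\,\Gamma(1-\frac s2)^2}.
\]
The quotients $\beta_j(s)=A_j(s)/A_j(1-s)$ are holomorphic near $s_0$. They are real and non-zero on $[\frac12,1)$, and have modulus one on $\operatorname{Re}s=\frac12$. The reflection formula gives $\beta_0/\beta_1=\cot^2(\pi s/2)$.

For $u\in E_\ell$, the zero modes at the two circles belong to a single solution on the collar. Therefore
\begin{equation}\label{eq:match}
a_j=\xi\beta_j(s)\,b_j\qquad(j=0,1)
\end{equation}
holds with $\xi=\ell^{2s-1}$. (At $s=\frac12$ it holds trivially.) Eliminating $\xi$, we see that the tame quadratic form
\begin{equation}\label{eq:Q}
Q=\sin^2(\tfrac{\pi s}2)\,a_0b_1-\cos^2(\tfrac{\pi s}2)\,a_1b_0=(a_-b_+-a_+b_-)-\cos(\pi s)(a_+b_+-a_-b_-)
\end{equation}
vanishes on $E_\ell$.

\subsection{The branch is algebraic}
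\begin{prop}\label{prop:algebraic}
The restriction of every scalar tame function to the branch lies in $\K$.
\end{prop}
\begin{proof}
We find a function $F$ as in Lemma \ref{lem:weier}. In case (iii), take $F=s-s_0$. Otherwise, put $m=1$ in case (i) and $m=2$ in case (ii), and consider the condition
\begin{equation}\label{eq:condition}
\text{$Q$ vanishes on some $m$-dimensional subspace of $\mathcal S^c(\ell,t,s)$.}
\end{equation}
Grassmannians are projective. By elimination theory, \eqref{eq:condition} is thus equivalent to the vanishing of finitely many polynomials in the coefficients of $Q$ and the entries of the matrix of Proposition \ref{prop:matrix}(1). These polynomials are tame functions, and they vanish along the branch. It suffices to show that \eqref{eq:condition} fails at $(0,0,s)$ for some $s$ arbitrarily close to $s_0$. We take $\operatorname{Re}s>\frac12$ and $s\notin\R$, and use Proposition \ref{prop:matrix}(3).

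In case (ii), the subspace would contain $\mathcal E_+$, and
\[
(2s-1)^{-2}Q(\mathcal E_+)=-\phi_{+-}-\cos(\pi s)\,\phi_{++}.
\]
In case (i), $\phi_{1+}$ and $\phi_{1-}$ are not both identically zero. Away from their common zeros, the vanishing of the zero mode in the cusp $1$ shows that the subspace is spanned by $\mathcal E=\phi_{1-}\mathcal E_+-\phi_{1+}\mathcal E_-$. Since $\phi_{+-}=\phi_{-+}$,
\[
(2s-1)^{-2}Q(\mathcal E)=R-\cos(\pi s)\,D,
\]
where $D$ is as in Definition \ref{def:unb} and $R$ is a homogeneous cubic polynomial in the $\phi_{ij}$.

In both cases, cancel the gamma factors of \eqref{eq:dirichlet}. What remains has the form $R_1-\cos(\pi s)D_1$, where $R_1$ and $D_1\not\equiv0$ are absolutely convergent generalized Dirichlet series on $\operatorname{Re}s>1$. On a vertical line far to the right, $R_1$ is bounded, $|D_1|$ is bounded below, and $\cos(\pi s)$ is unbounded. So this meromorphic function is not identically zero, and \eqref{eq:condition} fails outside a discrete set of the $s$ considered.
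\end{proof}

\subsection{Proof of Theorem C}
\begin{proof}[Proof of Theorem C]
Suppose that the first alternative fails. By Proposition \ref{prop:sheets}(3), $P_\gamma$ is then non-zero on $E_\ell$ for all $\ell$ outside a discrete set. We know that $s\in\K$. If $s\equiv\frac12$, then $\lambda\equiv\frac14$ and we are done. Otherwise, $s\neq\frac12$ for all small $\ell$.

Let $W_\ell\subset\C^4$ be the image of $\mathcal S^c$ under $(a_0,a_1,b_0,b_1)$, along the branch. By Propositions \ref{prop:matrix}(1) and \ref{prop:algebraic} and linear algebra over $\K$, it has a basis with entries in $\K$, valid for all small $\ell$. For $\xi\in\C$, let $\Lambda_\xi\subset\C^4$ be the plane defined by \eqref{eq:match}. The condition $W_\ell\cap\Lambda_\xi\neq0$ is the vanishing of finitely many minors, which lie in $\K[\xi]$.

We claim that some minor is a non-zero polynomial. Fix a small $\ell$. Call $\xi$ admissible if $s$ and $\xi$ are both real, or if $\operatorname{Re}s=\frac12$ and $|\xi|=1$. In the first case, $a_j$ and $b_j$ are real forms. In the second, $a_j(\overline u)=-\overline{b_j(u)}$. So for admissible $\xi$, the equations \eqref{eq:match} are invariant under $u\mapsto\overline u$. If $W_\ell\cap\Lambda_\xi\neq0$, this intersection therefore contains a non-zero vector $(a,b)$ coming from a real function. This vector satisfies
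\[
\beta_0b_0^2+\beta_1b_1^2\neq0.
\]
Indeed, for real $s$ the $b_j$ are real and $\beta_0/\beta_1>0$, while for $\operatorname{Re}s=\frac12$ we have $\xi\sum\beta_jb_j^2=\sum a_jb_j=-\sum|b_j|^2$. If $(\tilde a,\tilde b)\in W_\ell\cap\Lambda_{\tilde\xi}$ is a second such vector, Proposition \ref{prop:matrix}(2) gives
\[
0=\sum_j(a_j\tilde b_j-b_j\tilde a_j)=(\xi-\tilde\xi)\sum_j\beta_jb_j\tilde b_j .
\]
A bilinear form on $\C^2$ does not admit three pairwise orthogonal non-isotropic vectors. So $W_\ell$ meets $\Lambda_\xi$ for at most two admissible $\xi$, which proves the claim.

A cusp form with non-zero period gives a non-zero vector of $W_\ell\cap\Lambda_\xi$ for $\xi=\ell^{2s-1}$. Hence $\ell^{2s-1}$ is a root of a non-zero polynomial over $\K$, and so it lies in $\K$. By Lemma \ref{lem:field}, $s$ is a rational constant, necessarily in $[\frac12,1)$. Since $\lambda$ is analytic, it is a constant in $\Q\cap(0,\frac14]$ along the whole path.
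\end{proof}

\section{Periods over twisted curves}\label{sec:D}
We work in the setting of Theorem D. By Lemma \ref{lem:decay}, we may assume that $u_\ell$ converges to a non-zero cusp form $u_0$ on $Y_1\sqcup Y_2$, with eigenvalue $\lambda_0>0$.

\subsection{The curves and their axes}
Put $\epsilon=\ell/2$. For $i=1,2$, develop the $i$-th side of $\alpha$ so that the collar is developed by $z_\ell$, with this side at $y<\pi/2\ell$. Its holonomy group $\Gamma_i$ depends analytically on $\ell^2$, and the semicircle $L=\{|z|=1/\epsilon\}$ is a lift of $\alpha$. Let $u^i_\ell$ be the corresponding lift of $u_\ell$ to $\HH$.

The two sides are glued by $\theta+iy\mapsto\vartheta+i\pi/\ell-(\theta+iy)$, where $\vartheta$ is the constant twist. Replacing $\vartheta$ by $\vartheta+j$, with $j\in\Z$, and conjugating by $z_\ell$, we obtain the half-turn $G_j=G(\sigma_j)$, where
\[
G(\sigma)=\begin{pmatrix}\sigma&-1\\ \epsilon^2&-\sigma\end{pmatrix},\qquad\sigma_j=\epsilon\tanh(\epsilon(\vartheta+j))=\epsilon^2(\vartheta+j)+O(\epsilon^4)
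\]
for fixed $j$. We have $u^2_\ell=u^1_\ell\circ G_j$ for every $j$. We will treat $\sigma$ as a variable independent of $\ell$.

On the $i$-th side, choose a simple arc $\eta_i$ from a cusp to $\alpha$, and lift it to an arc that ends on $L$. Let $p_i\in\Gamma_i$ be the positively oriented primitive parabolic at its ideal endpoint, represented with trace $2$. Let $c_i\neq0$ be the lower left entry of $p_i$ at $\ell=0$. Joining $\eta_1$ to $\eta_2$ by a spiral in the collar gives a simple arc between two cusps. The boundary of a regular neighbourhood of this arc is an essential simple closed curve, represented by
\[
\gamma_j=p_1G_jp_2G_j^{-1}.
\]
The axis of $\gamma_j$ crosses $L$, $p_1L$ and $\gamma_jL$ in this order. Moving the second of the resulting segments by $(p_1G_j)^{-1}$, we see that the closed geodesic consists of the following two pieces. For $i=1,2$, the $i$-th piece is the segment from $L$ to $p_iL$ on the axis of $p_iG_jp_{3-i}G_j$, read in the development of the $i$-th side.

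At $\ell=\sigma=0$, the matrix $p_iG(\sigma)p_{3-i}G(\sigma)$ has the distinct eigenvalues $0$ and $c_1c_2$, with eigenlines $\infty$ and $p_i\infty$. Hence the unit normal $\nu_i(\ell,\sigma)$ of the geodesic joining its eigenlines is analytic in $(\ell^2,\sigma)$ near $(0,0)$. Let $\zeta_i(r)$ be the geodesic from $\infty$ to $p_i\infty$ at $\ell=0$, parametrized by arc length. Let $f_i(r)$ and $f_i^\perp(r)$ be the value and the normal derivative of the lift of $u_0$ along it. Since $u_0$ is a cusp form,
\begin{equation}\label{eq:double}
|f_i(r)|+|f_i^\perp(r)|\leq C\exp(-ce^{|r|}).
\end{equation}

Let $q$ be a real solution of \eqref{eq:legendre} with eigenvalue $\lambda_0$, and put
\begin{equation}\label{eq:M}
M_i(\nu)=\int_\R\Big(f_i(r)\,q'(\langle\zeta_i(r),\nu\rangle)\,\langle\nu_i(0,0),\nu\rangle-f_i^\perp(r)\,q(\langle\zeta_i(r),\nu\rangle)\Big)dr .
\end{equation}
This is the integral of $[u_0,q_\nu]$ over $\zeta_i$. We use only its Taylor series at $\nu_i(0,0)$, which is defined by differentiating under the integral sign.

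\begin{lem}\label{lem:flat}
For every $q$, the function $M_1(\nu_1(0,\sigma))+M_2(\nu_2(0,\sigma))$ vanishes to infinite order at $\sigma=0$.
\end{lem}
\begin{proof}
Fix $N$ and consider $0\leq j\leq N$. The axis with normal $\nu_i(\ell,\sigma_j)$ has one bounded endpoint, and the reciprocal of the other is $O(\ell^2)$. After rescaling by $\epsilon$, it converges to the imaginary axis and $L$ becomes the unit semicircle. The same holds at $p_iL$ after applying $p_i^{-1}$. Thus the $i$-th pieces of $\gamma_0,\dots,\gamma_N$ have endpoints at distance $o(1)$ from one another. The $i$-th piece of $\gamma_0$ has an arc length parametrization $\zeta_{i,\ell}$ converging to $\zeta_i$, with endpoints at $|r|=\log(1/\ell)+O(1)$. The distance from $\zeta_{i,\ell}(r)$ to $\alpha$ is at most $\log(1/\ell)-|r|+C$. By \eqref{eq:decay}, the Cauchy data of $u_\ell^i$ along this piece satisfy \eqref{eq:double}, uniformly in $\ell$.

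Let $q_\ell$ solve \eqref{eq:legendre} for the eigenvalue of $u_\ell$, with the same initial data as $q$. Define
\[
\Phi_\ell(\sigma)=\sum_{i=1,2}\int_{\zeta_{i,\ell}}\big[u_\ell^i,(q_\ell)_{\nu_i(\ell,\sigma)}\big].
\]
At $\sigma=\sigma_j$, move the paths of integration to the pieces of $\gamma_j$. The forms are closed, and the short connecting arcs along $L$ and $p_iL$ contribute $O(e^{-1/\ell})$ by \eqref{eq:decay}. Since $P_{\gamma_j}(u_\ell)=0$, formula \eqref{eq:green} gives $\Phi_\ell(\sigma_j)=O(e^{-1/\ell})$.

The points $\sigma_j$ are at least $c\ell^2$ apart. By the mean value theorem for divided differences, there is $\sigma_*=O(\ell^2)$ with
\[
\Phi_\ell^{(N)}(\sigma_*)=O(\ell^{-2N}e^{-1/\ell})\longrightarrow0 .
\]
At $\sigma_*$, the argument of $q_\ell$ is $O(\ell^2e^{|r|})=O(\ell)$. So the $N$-th derivative of the integrand is at most $Ce^{N|r|}\exp(-ce^{|r|})$. The lemma follows by dominated convergence.
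\end{proof}

\subsection{Proof of Theorem D}
\begin{proof}[Proof of Theorem D]
Suppose that the conclusion fails. In case (1), we may assume that $u_0=0$ on $Y_2$, so that $M_2=0$. In case (2), use $\iota$ to identify the two sides and take $\eta_2=\iota\eta_1$. Then $p_1=p_2$ and $u_\ell^1=u_\ell^2$, so the two terms in Lemma \ref{lem:flat} are equal. In both cases, $u_0\neq0$ on $Y_1$, and
\begin{equation}\label{eq:flat}
M_1(\nu_1(0,\sigma))\text{ vanishes to infinite order at }\sigma=0,\text{ for every }q.
\end{equation}

At $\ell=0$, the matrix $G(\sigma)$ acts by $z\mapsto1/\sigma-z$. Translating either development changes $1/\sigma$ by a constant, which does not affect \eqref{eq:flat}. We may therefore assume that $p_i=\left(\begin{smallmatrix}1&0\\c_i&1\end{smallmatrix}\right)$.

We claim that \eqref{eq:flat} holds with $c_2$ replaced by $c_1$. In case (2), these numbers are equal. In case (1), $Y_2$ has at least four cusps, so there are infinitely many choices of $\eta_2$. Since $\log|c_2|=d(\eta_2)$ in the notation of Section \ref{sec:eis}, they give infinitely many values of $c_2$. The matrix $c_2^{-1}p_1G(\sigma)p_2G(\sigma)$ is polynomial in $\sigma$ and $1/c_2$, and is independent of $c_2$ at $\sigma=0$. So the Taylor coefficients in \eqref{eq:flat} are polynomials in $1/c_2$. They have infinitely many zeros, and the claim follows.

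For $c_2=c_1$, the eigenlines are those of $p_1G(\sigma)$. The geodesic joining them has the equation
\[
(1-c_1\operatorname{Re}z)+\sigma(c_1|z|^2-2\operatorname{Re}z)=0 .
\]
These geodesics are the rotations of $\zeta_1$ about the point $1/c_1+i/|c_1|$, through an angle $\varphi(\sigma)$ with $\varphi'(0)\neq0$. Measure $r$ from that point. By \eqref{eq:M},
\[
\int_\R\Big(f_1(r)\,q'(\sin\varphi\sinh r)\cos\varphi-f_1^\perp(r)\,q(\sin\varphi\sinh r)\Big)dr
\]
vanishes to infinite order at $\varphi=0$. If $q$ is even or odd, the two terms have opposite parities in $\varphi$, so each vanishes to infinite order. The Taylor coefficients of $q$ satisfy
\[
(k+1)(k+2)\,q_{k+2}=-(k(k+1)+\lambda_0)\,q_k .
\]
As $\lambda_0>0$, all even coefficients of the even solution and all odd coefficients of the odd solution are non-zero. Using both solutions, we obtain
\[
\int_\R f_1(r)\sinh^kr\,dr=\int_\R f_1^\perp(r)\sinh^kr\,dr=0\qquad\text{for all }k\geq0 .
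\]
In the variable $v=\sinh r$, the measures $f_1\,dr$ and $f_1^\perp dr$ decay exponentially, by \eqref{eq:double}. Their Fourier transforms are holomorphic in a strip and vanish to infinite order at the origin. Hence $f_1=f_1^\perp=0$. An eigenfunction with zero Cauchy data along a geodesic vanishes identically. So $u_0=0$ on $Y_1$, a contradiction.
\end{proof}

\section{Generic spectra}\label{sec:AB}
For fixed Fenchel--Nielsen coordinates, the map sending $X$ to the limit $Y$ of the pinching path through $X$ is a coordinate projection. The preimage of a thin set under this map is thin.

\begin{prop}\label{prop:all}
Let $(U,\lambda)$ be a sheet. Assume that $n\geq1$ and $(g,n)\neq(0,3),(1,1)$, or that $n=0$ and the sheet has rank at least two or constant eigenvalue. Along every pinching path that starts in $U$, there is a sequence $\ell\to0$ such that $E_\ell\neq0$, the eigenvalues are bounded, and all periods vanish on $E_\ell$. In particular, the limit $Y$ has a non-zero cusp form.
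\end{prop}
\begin{proof}
Fix a simple closed geodesic $\gamma$. A generic $X\in U$ has $\lambda(X)\notin\Q\cap(0,\frac14]$. This is clear if $\lambda$ is not constant, and follows from Lemma \ref{lem:small} if it is. If $n\geq1$, Lemma \ref{lem:unb} also shows that pinching $\gamma$ from a generic $X$ leads to an unbalanced limit. For such $X$, continue the sheet along this pinching path. By Theorem C and continuity, $P_\gamma$ vanishes on $E(X,\lambda(X))$. By continuity again, it vanishes over all of $U$.

Now continue the sheet along the given pinching path. There are countably many simple closed geodesics. By Proposition \ref{prop:sheets}(3), all periods vanish on $E_\ell$ for $\ell$ outside a countable set. Lemmas \ref{lem:limit} and \ref{lem:decay} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $(g,n)\neq(0,3),(1,1)$. We argue by induction on $3g-3+n$. If the surfaces with a cusp form do not form a thin set, Proposition \ref{prop:sheets}(1) gives a sheet $(U,\lambda)$.

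Suppose that $(g,n)=(0,4)$. The Klein group acts on the fibres of the sheet, and each of its characters is trivial on some involution. So some involution $\iota$ fixes a non-zero vector in the fibres. Choose $\alpha$ such that $\iota$ exchanges its two sides, and pinch $\alpha$. The representation on the bundle of Proposition \ref{prop:sheets}(3) varies continuously, so its character is constant. The spaces $E_\ell$ of Proposition \ref{prop:all} therefore contain real $\iota$-invariant unit vectors. This contradicts Theorem D(2).

Suppose that $g=0$ and $n\geq5$. Pinch a curve that encloses two punctures, starting from a generic point of $U$. By induction, $Y_2$ has no cusp form. So every limit of real unit vectors in the spaces $E_\ell$ vanishes on $Y_2$. This contradicts Theorem D(1).

Suppose that $g\geq1$. Pinch a non-separating curve, starting from a generic point of $U$. The limit $Y$ has type $(g-1,n+2)\neq(0,3),(1,1)$, so by induction it has no cusp form. This contradicts Proposition \ref{prop:all} and completes the induction. A surface without cusp forms has all its eigenvalues in $[0,\frac14)$, where there are at most $2g-2+n$ of them \cite{OR}.

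Finally, let $(g,n)=(1,1)$. The quotient of $X$ by the elliptic involution is a sphere with one cusp and three cone points of order two. Sending the three elliptic generators to the three non-zero elements of $(\Z/2)^2$ defines a cover of this orbifold by a four-punctured sphere. This construction identifies the two Teichm\"uller spaces analytically. An even cusp form on $X$ descends to the orbifold and lifts to a cusp form on the sphere. By the case $(0,4)$, a generic $X$ has none.
\end{proof}

\begin{proof}[Proof of Theorem B]
The eigenvalue $0$ is always simple. If either assertion fails, Proposition \ref{prop:sheets}(1) gives a sheet of rank at least two or a sheet with constant eigenvalue. Pinch a non-separating curve, starting from a generic point of this sheet. The limit has type $(g-1,2)$, so it has no cusp form by Theorem A. This contradicts Proposition \ref{prop:all}.
\end{proof}

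\begin{thebibliography}{99}
\bibitem{BMM} W. Ballmann, H. Matthiesen and S. Mondal, \emph{Small eigenvalues of surfaces of finite type}, Compos. Math. 153 (2017).
\bibitem{Bal} W. Balser, \emph{Formal power series and linear systems of meromorphic ordinary differential equations}, Springer, 2000.
\bibitem{BEE} F. Bonsante and C. El Emam, \emph{On immersions of surfaces into $SL(2,\C)$ and geometric consequences}, Int. Math. Res. Not. (2022).
\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Pseudo-laplaciens II}, Ann. Inst. Fourier 33 (1983).
\bibitem{ES} C. El Emam and N. Sagman, \emph{Complex harmonic maps and rank 2 higher Teichm\"uller theory}, arXiv:2506.11746.
\bibitem{HJ2} L. Hillairet and C. Judge, \emph{Spectral simplicity and asymptotic separation of variables}, Comm. Math. Phys. 302 (2011).
\bibitem{HJ} L. Hillairet and C. Judge, \emph{Hyperbolic triangles without embedded eigenvalues}, Ann. of Math. 187 (2018).
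\bibitem{Il} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{J1} C. Judge, \emph{On the existence of Maass cusp forms on hyperbolic surfaces with cone points}, J. Amer. Math. Soc. 8 (1995).
\bibitem{J2} C. Judge, \emph{Tracking eigenvalues to the frontier of moduli space II: limits for eigenvalue branches}, Geom. Funct. Anal. 12 (2002).
\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.
\bibitem{Kim} Y.-H. Kim, \emph{Holomorphic extensions of Laplacians and their determinants}, Adv. Math. 211 (2007).
\bibitem{LZ} J. Lewis and D. Zagier, \emph{Period functions for Maass wave forms I}, Ann. of Math. 153 (2001).
\bibitem{Luo} W. Luo, \emph{Nonvanishing of $L$-values and the Weyl law}, Ann. of Math. 154 (2001).
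\bibitem{OR} J.-P. Otal and E. Rosas, \emph{Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$}, Duke Math. J. 150 (2009).
\bibitem{PS} R. Phillips and P. Sarnak, \emph{On cusp forms for co-finite subgroups of $PSL(2,\R)$}, Invent. Math. 80 (1985).
\bibitem{Sa} P. Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull. Amer. Math. Soc. 40 (2003).
\bibitem{Uh} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976).
\bibitem{W1} S. Wolpert, \emph{Spectral limits for hyperbolic surfaces I, II}, Invent. Math. 108 (1992).
\bibitem{W2} S. Wolpert, \emph{Disappearance of cusp forms in special families}, Ann. of Math. 139 (1994).
\end{thebibliography}
\end{document}
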